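# The scaling hypothesis for Smoluchowski's coagulation equation fails for an open set of positive kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling hypothesis predicts that finite-mass solutions of Smoluchowski's coagulation equation with a homogeneous non-gelling kernel become self-similar. We disprove it in every degree of homogeneity $\gamma<1$, with strictly positive, real-analytic kernels. For $\gamma=0$ the kernel can be a rational function bounded between two positive constants. The failure is stable under perturbation of the kernel and the initial datum, and occurs for both monodisperse and smooth data. For the same kernels we construct solutions whose rescaled mass distribution is a nonconstant periodic function of $\log t$.

## 1. Introduction

Smoluchowski's equation for the concentration $f_t(dx)$ of clusters of size $x>0$ is

$$
\frac{d}{dt}\langle f_t,g\rangle=\frac12\iint K(x,y)\,\Delta g(x,y)\,f_t(dx)f_t(dy),\qquad \Delta g=g(x+y)-g(x)-g(y). \tag{1}
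$$

We start at time $t=1$ and normalise the mass by $\langle f_t,x\rangle=1$. For a non-gelling kernel homogeneous of degree $\gamma<1$, the *scaling hypothesis* [5, 13] predicts that $S(t)^2f_t(S(t)x)$ approaches a fixed profile. We consider a very weak form of it.

> **(SH)** There is a function $S(t)>0$ such that the image of $xf_t(dx)$ under $x\mapsto x/S(t)$ converges vaguely on $(0,\infty)$ to a nonzero measure as $t\to\infty$.

### Previous results

Menon and Pego [14] characterised convergence to self-similarity for the solvable kernels. Self-similar profiles exist for large classes of kernels [6, 8]. Cañizo and Throm [4] proved the scaling hypothesis for small bounded perturbations of the constant kernel.

In the opposite direction, the following is known.

- Laurençot, Niethammer and Velázquez [12] proved oscillations for the singular diagonal kernel, where only equal sizes merge. The equation then decouples over the dyadic lattices $\theta2^{\mathbb Z}$.
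- Herrmann, Niethammer and Velázquez [10] gave formal and numerical evidence of instability for near-diagonal kernels of degree one.
- Bonacini, Niethammer and Velázquez [2, 3] proved stability of dyadic peak solutions for a coagulation–fragmentation equation whose coagulation kernel vanishes away from the diagonal. They expected an analogue for pure coagulation.
- Ferreira, Lukkarinen, Nota and Velázquez [7] constructed, for some positive kernels, stationary constant-flux solutions that oscillate in $\log x$. These have infinite mass.

The dynamical results [2, 3, 12] rely on dyadic lattices being exactly invariant. A positive kernel destroys this invariance at once. To my knowledge, no counterexample to (SH) with a positive homogeneous kernel of degree less than one was known.

### New results

Fix real numbers $\alpha,\beta$ with

$$\beta<1,\qquad \gamma:=\alpha+\beta<1.$$

Put

$$\lambda=1-\gamma,\qquad s(t)=t^{1/\lambda},\qquad H(x,y)=\min(x,y)^\alpha\max(x,y)^\beta .$$

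For $\alpha\le\beta$, $H$ is comparable to the standard kernel $x^\alpha y^\beta+x^\beta y^\alpha$. For small $\delta>0$ set

$$\sigma=\delta^\lambda,\qquad \omega=\max(\delta,\sigma)^{1/3},\qquad \eta=\sigma\omega .$$

Given $A\ge1$, call $K$ an *$(A,\delta)$-kernel* if $K=K_1+K_2+K_3$, where the $K_i$ are symmetric Borel functions satisfying, for $x\le y$,

$$
\begin{aligned}
(xy)^{\gamma/2}\,\mathbf 1_{y\le1.43x}&\le K_1\le (xy)^{\gamma/2}\,\mathbf 1_{y\le1.45x},\\
Ay^\gamma\,\mathbf 1_{\delta^2\le x/y\le\delta}&\le K_2\le Ay^\gamma\,\mathbf 1_{\delta^2/2\le x/y\le2\delta},\\
0&\le K_3\le\sigma^2H .
\end{aligned}\tag{2}
$$

Call a nonnegative initial measure *regular* if it has unit mass, finite second moment, and support bounded away from zero. Regular data have unique global mass-conserving solutions (Section 2). Let $\mu_t$ be the image of $xf_t(dx)$ under $x\mapsto x/s(t)$, and set

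$$\nu=\frac{2\pi}{\log2},\qquad Z(\mu)=\int x^{i\nu}\,\mu(dx).$$

**Theorem A.** *There is $A=A(\alpha,\beta)$ with the following property. Let $\kappa>0$, let $\delta$ be sufficiently small in terms of $\alpha,\beta,\kappa$, and let $K$ be any $(A,\delta)$-kernel. Suppose that $f_1$ is regular and*

$$\langle f_1,x^\gamma\rangle<3,\qquad \langle f_1,(x-1)^2\rangle<\eta .$$

*Then $(\mu_t)_{t\ge1}$ is tight on $(0,\infty)$, and:*

*(a) $|Z(\mu_t)|\ge1-\kappa$ for all $t\ge1$;*

*(b) a continuous argument $\vartheta(t)$ of $Z(\mu_t)$ is locally Lipschitz, and $|t\vartheta'(t)+\nu/\lambda|\le\kappa$ almost everywhere;*

*(c) (SH) fails, whatever the function $S$.*

These data include smooth compactly supported densities. They also include the unit point mass at $1$, so the theorem applies to the discrete coagulation equations with monodisperse data.

**Corollary B.** *Let $H_0$ be continuous, symmetric, homogeneous of degree $\gamma$, and bounded above and below by positive multiples of $H$. Then (SH) fails, for the data of Theorem A, for the following kernels:*

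*(i) $H_0+MK_*$ for all large $M$, where $K_*\ge0$ is a smooth symmetric kernel, homogeneous of degree $\gamma$, that vanishes for $x/y$ outside a compact subset of $(0,\infty)$;*

*(ii) $H_0(x,y)\,P\big(xy/(x+y)^2\big)$, for some polynomial $P$ that is positive on $[0,1/4]$.*

*It also fails for every symmetric Borel kernel sufficiently close to one of these in the norm $\sup|K|/H$.*

For example, $H_0$ may be the constant kernel, the kernel $(xy)^{\gamma/2}$, or the Brownian kernel $(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$. Taking $H_0=1$ shows that the smallness assumption in [4] cannot be removed.

**Theorem C.** *Let $A,\kappa,\delta,K$ be as in Theorem A, with $K$ continuous and homogeneous of degree $\gamma$. There are $b>1$ with $|b-2^\lambda|\le\kappa$ and a unit-mass weak solution $(f_t)_{t>0}$ such that $\mu_{bt}=\mu_t$ for all $t>0$. This solution satisfies (a)–(c), so it is not self-similar.*

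We do not decide (SH) for the unmodified Brownian kernel or any other particular physical kernel. Nor do we prove that the solutions in Theorem A converge to the periodic solution.

### Method

The strategy comes from Gabriel and Martin's analysis of equal mitosis [9]. There the non-decaying modes are the functions with $\varphi(2x)=2\varphi(x)$. Relaxation is proved on each dyadic lattice by Harris's theorem, with constants *independent of the lattice*. The ingredients are a Lyapunov bound for extreme sizes and a lower bound propagated by successive doublings.

We carry out a nonlinear, quadratic version of this scheme, in the spirit of the Lyapunov–Poincaré method [1]. A function with $\varphi(2x)=2\varphi(x)$ measures the distance of the mass from a lattice. The kernel $K_1$ reduces the variance of each peak, a mechanism also used in [3]. The kernel $K_2$ removes very small clusters, for which that mechanism is not reliable. The lattice may drift, but the contraction is uniform in the lattice, so we can re-centre and repeat indefinitely. The drift is much slower than the growth of $s(t)$, and this excludes self-similarity.

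**Notation.** Constants $c,C>0$ depend only on $\alpha,\beta$ unless indicated otherwise. They do not depend on $A$ until $A$ is fixed in Lemma 3. We always take $\delta$ small. Write $s=s(t)$, $\partial=t\,\frac d{dt}$, and

$$Q_i[g]=\frac t2\iint K_i\,\Delta g\,df_t\,df_t,\qquad\text{so that}\qquad \partial\langle f_t,g\rangle=\sum_{i=1}^3Q_i[g].$$

## 2. A priori bounds

If a kernel is bounded by a multiple of $1+x+y$ and $\langle f_1,(1+x)^2\rangle<\infty$, then (1) has a unique global solution. It conserves mass and has locally bounded second moment [15, Theorem 2.1 and its proof].

This applies to regular data. Indeed, the solution stays in a half-line $[x_0,\infty)$, on which $K$ is bounded by a multiple of $(x+y)^{\max(0,\beta,\gamma)}$. For such solutions (1) holds for every bounded Borel $g$, with a continuous right-hand side. By truncation it also holds for $g=x^2$.

Let $m_t(R)=\int_{(0,R]}x\,f_t(dx)$ and $M_2(t)=\langle f_t,x^2\rangle$. We shall propagate the bounds

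$$m_t(R)\le B_1(R/s)^\lambda\quad(R>0),\qquad M_2(t)\le B_2\,s. \tag{3}$$

The first bound and the unit mass imply the following, with constants depending also on $B_1$:

$$r(x):=t\int K_1(x,y)f_t(dy)\le C\min\{1,(s/x)^\lambda\}, \tag{4}$$

$$t\int_{x\le y}K_2(x,y)\,x f_t(dx)\le CA\sigma y,\qquad t\int_{x\le y}K_3(x,y)\,xf_t(dx)\le C\sigma^2y, \tag{5}$$

$$t\int_{y\ge x}(K_2+K_3)(x,y)f_t(dy)\le CA(\delta s/x)^\lambda . \tag{6}$$

For (4), use $r(x)\le Ctx^{-\lambda}m_t(2x)$. The first integral in (5) is at most $tAy^\gamma m_t(2\delta y)$. For the second, dyadic summation and $\alpha+\lambda=1-\beta>0$ give

$$t\int_{x\le y}x^{1+\alpha}f_t(dx)\le Cy^{1-\beta}. \tag{7}$$

For (6), note that $K_2\le Ay(2\delta/x)^\lambda$ and $K_3\le\sigma^2yx^{-\lambda}$ when $y\ge x$.

By (4), for each $\varepsilon>0$,

$$(x/s)\,r(x)\le\varepsilon\,x/s+C_\varepsilon . \tag{8}$$

**Lemma 1.** *There are $B_1,B_2\ge3$, depending only on $\alpha,\beta$, such that if $A\sigma$ is small enough and a regular datum satisfies (3) at $t=1$, then (3) holds for all $t\ge1$. Moreover,*

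$$\partial(M_2/s)\le-\frac1{2\lambda}\Big(\frac{M_2}s-\frac{B_2}2\Big). \tag{9}$$

*Proof.* For $g=x\mathbf 1_{(0,R]}$ we have $\Delta g\le0$ everywhere, and $\Delta g\le-R$ on $(R/2,R]^2$. Split $(R/2,R]$ at $R/\sqrt2$. For two sizes in the same part, $K_1\ge cR^\gamma$. Hence

$$\frac d{dt}m_t(R)\le-cR^{-\lambda}\big(m_t(R)-m_t(R/2)\big)^2 .$$

Choose $B_1\ge3$ with $cB_1(1-2^{-\lambda})^2>1$. Suppose the first bound in (3) holds at $R/2$ for all $t$. Whenever $m_t(R)=B_1R^\lambda/t$, the derivative above is strictly less than $-B_1R^\lambda/t^2$. So the bound holds at $R$ for all $t$. It is trivial below the support, and therefore follows for every $R$ by induction.

Next, (4), (5) and (8) give, for small $A\sigma$,

$$\partial M_2=t\iint Kxy\,df_t\,df_t\le C\langle f_t,x^2r\rangle+CA\sigma M_2\le\frac{M_2}{2\lambda}+C_0s .$$

Take $B_2=\max(3,4\lambda C_0)$. This yields (9), and hence the second bound. ∎

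Call $(f_t)_{t\ge1}$ a *tame solution* if $xf_t$ is a weakly continuous family of probability measures satisfying (3), and the time-integrated form of (1) holds for $g\in C_c^1(0,\infty)$. The solutions in Lemma 1 are tame.

For a tame solution, (1) extends to every locally Lipschitz $g$ with $g(0+)=0$ and $|g'|\le C(1+x)$. To see this, approximate $g$ by $C_c^1$ functions with a uniform bound of this form. They satisfy $|\Delta g|\le C(\min(x,y)+xy)$, so dominated convergence applies by (3)–(5).

In Sections 3–6, $f$ is any tame solution, and differential inequalities hold almost everywhere.

Fix $L$ with $B_1L^{-\lambda}+B_2/L\le\frac12$. By (3), **at least half of the mass lies in $[s/L,Ls]$**. Consequently,

$$t\int_{y\ge x}K_2(x,y)f_t(dy)\ge\frac A{2L^\lambda}\qquad\text{for } L\delta^2s\le x\le\delta s/L. \tag{10}$$

## 3. Distance from a dyadic lattice

A *lattice* is a set $\Gamma=\theta2^{\mathbb Z}$ with $\theta>0$. For $p\in\Gamma$ define the *cell* and the *core*

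$$J_p=[p/\sqrt2,\sqrt2p),\qquad I_p=[0.99p,1.01p].$$

The cells partition $(0,\infty)$. A size is *stray* if it lies in no core. The larger of $x\in J_p$ and $y\in I_p$ is less than $1.43$ times the smaller, so

$$K_1\ge cp^\gamma\quad\text{on }J_p\times I_p. \tag{11}$$

Put $d_\Gamma(x)=\operatorname{dist}(\log x,\log\Gamma)$ and

$$\varphi(x)=\varphi_\Gamma(x)=\min_{p\in\Gamma}\frac{(x-p)^2}p=x\,\big(2\cosh d_\Gamma(x)-2\big).$$

For $x\in J_p$ the minimum is attained at $p$. The function $\varphi$ is $1$-Lipschitz, and

$$x\,d_\Gamma(x)^2\le\varphi(x)\le2x\,d_\Gamma(x)^2\le x,\qquad \varphi(x)\ge cx\ \text{ if $x$ is stray}. \tag{12}$$

**Lemma 2.** *Suppose $K_1(x,y)>0$.*

1. *If $x,y\in J_p$, then $\Delta\varphi=-(x-y)^2/(2p)$.*
2. *If $x$ or $y$ lies in a core, then $\Delta\varphi\le0$.*
3. *If both are stray, then $\Delta\varphi\le C\varphi(x)$.*

*Proof.* The first statement is a direct computation, since $x+y\in J_{2p}$. The third follows from $\Delta\varphi\le x+y\le3x$ and (12).

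For the second, rescale so that $1\in\Gamma$ and $y\in I_1$. Then $x\in[0.68,1.47]$, and we may assume $x\notin J_1$. If $x<1/\sqrt2$, then

$$\varphi(x+y)\le\tfrac12(0.33)^2<2(0.18)^2\le\varphi(x).$$

If $x\ge\sqrt2$, then

$$\varphi(x+y)\le\tfrac12(0.48)^2<\tfrac12(0.53)^2\le\varphi(x).\qquad∎$$

Define

$$V=V_\Gamma(t)=\langle f_t,\varphi\rangle,\qquad T=\langle f_t,x\varphi\rangle/s,$$

and the dissipation $D=D_1+D_2$, where

$$D_1=t\sum_{p\in\Gamma}\iint_{J_p\times J_p}K_1\frac{(x-y)^2}{4p}\,df_t\,df_t,\qquad D_2=\int_{x\le\delta s/L}\varphi\,df_t .$$

**Lemma 3.** *One can fix $A=A(\alpha,\beta)$ so that, for every lattice,*

$$\partial V\le-D+C\big(V^2/\sigma+\sigma\sqrt V+\sigma\delta+\sigma^2\big), \tag{13}$$

$$\partial T\le-\frac T{2\lambda}+C(V+\sigma\delta+\sigma^2). \tag{14}$$

*Proof.* The stray mass is at most $CV$. So stray partners contribute at most $C\min\{1,V(s/x)^\lambda\}$ to $r(x)$. By Lemma 2,

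$$Q_1[\varphi]\le-D_1+C_1\int\varphi(x)\min\{1,V(s/x)^\lambda\}\,df_t\le-D_1+C_1D_2+CV^2/\sigma ,$$

where $C_1$ does not depend on $A$. **Fix $A=2L^\lambda(C_1+1)$.**

If $x\le2\delta y$ and $y\in J_p$, then

$$\varphi(x+y)-\varphi(y)\le\frac{2x|y-p|+x^2}p\le Cx\Big(\sqrt{\varphi(y)/y}+\delta\Big). \tag{15}$$

We estimate this part of $\Delta\varphi$ by (5) and Cauchy–Schwarz, and the remaining part $-\varphi(x)$ by (10). The mass below $L\delta^2s$ is at most $C\sigma^2$, so

$$Q_2[\varphi]\le-(C_1+1)D_2+C\sigma^2+C\sigma(\sqrt V+\delta).$$

Finally, $\Delta\varphi\le\min(x,y)$ and (5) give $Q_3[\varphi]\le C\sigma^2$. This proves (13).

For (14), start from $\partial T=-T/\lambda+\sum_iQ_i[x\varphi]/s$. Where $K_1>0$, Lemma 2 gives $\Delta(x\varphi)\le C(x\varphi(x)+y\varphi(y))$. By (8),

$$Q_1[x\varphi]/s\le T/(4\lambda)+CV .$$

For $x\le2\delta y$, (15) and $\varphi(y)\le y$ give $\Delta(x\varphi)\le Cxy(\sqrt{\varphi(y)/y}+\delta)$. By (3), (5) and Cauchy–Schwarz,

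$$Q_2[x\varphi]/s\le C\sigma(\sqrt T+\delta)\le T/(4\lambda)+C(\sigma^2+\sigma\delta).$$

Lastly, $\Delta(x\varphi)\le Cxy$ everywhere, so $Q_3[x\varphi]/s\le C\sigma^2$. ∎

Set $\ell=\omega^{-1/2}$. As $\delta\to0$, $\ell$ grows like a positive power of $1/\delta$, so $e^{-c\ell}$ is smaller than every power of $\delta$.

Since $\sigma,\delta\le\omega^3$, the error term in (13) is at most $C\eta\omega$ as long as $V\le12\eta$. Also $T\le B_2$ at all times. Suppose that

$$V_\Gamma(t_0)\le\eta \tag{16}$$

for some $t_0\ge1$. For small $\delta$, a continuity argument using (13) gives

$$V(t)+\int_{t_0}^tD(t')\frac{dt'}{t'}\le V(t_0)+C\eta\sqrt\omega\le2\eta\qquad(t_0\le t\le e^{2\ell}t_0). \tag{17}$$

Then (14) gives

$$T(t)\le C\eta\qquad(e^\ell t_0\le t\le e^{2\ell}t_0). \tag{18}$$

## 4. The relevant cores are occupied

To use the dissipation we need lower bounds on the rescaled reaction rates

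$$\rho_p(t)=t\,p^\gamma f_t(I_p).$$

**Lemma 4.** *For each $\Lambda\ge1$ there is $c_\Lambda>0$ such that the following holds for $\delta$ small in terms of $\Lambda$. Under (16), $\rho_p(\tau)\ge c_\Lambda$ whenever*

$$\tfrac12e^\ell t_0\le\tau\le e^{2\ell}t_0,\qquad p\in\Gamma,\qquad \delta s(\tau)/\Lambda\le p\le\Lambda s(\tau).$$

*Proof.* **Step 1: a logistic inequality.** Fix a Lipschitz function $0\le\chi\le1$ that equals $1$ on $[0.99,1.01]$ and is supported in $(1/\sqrt2,\sqrt2)$. For every $p\in\Gamma$ and $t\in[t_0,e^{2\ell}t_0]$ put

$$\chi_p(x)=\chi(x/p),\qquad n_p=tp^\gamma\langle f_t,\chi_p\rangle,\qquad q_p=(\delta s/p)^\lambda .$$

Note that $\partial q_p=q_p$, and $n_p\le C$ by (3). By (12) and (17),

$$tp^\gamma f_t\big(\{x\in[p/3,3p]:x\text{ stray}\}\big)\le C\eta\,tp^{-\lambda}=C\omega q_p .$$

In particular, $\rho_p\le n_p\le\rho_p+C\omega q_p$.

We estimate the terms of $\partial n_p=n_p+tp^\gamma\sum_iQ_i[\chi_p]$. Under $K_1$, a size $x\in I_p$ interacts only with $I_p$ and with stray sizes. Thus $r(x)\le C(\rho_p+\omega q_p)$ on $I_p$, while $r\le C$ on the rest of $J_p$. The loss due to $K_1$ is therefore at most $Cn_p^2+C\omega q_p$. Two sizes in $I_{p/2}$ have their sum in $I_p$, so the gain is at least

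$$c\rho_{p/2}^2\ge cn_{p/2}^2-C\omega q_p .$$

For $K_2+K_3$, use

$$\Delta\chi_p\ge-\chi_p(x)-C(x/p)\mathbf 1_{J_p}(y)\qquad(x\le y).$$

By (3), (5) and (6), their contribution is at least $-Cq_pn_p-C\sigma$. Altogether,

$$\partial n_p\ge n_p(1-C_2n_p-C_2q_p)+cn_{p/2}^2-C(\omega q_p+\sigma). \tag{19}$$

**Step 2: filling a core by doublings.** Let $p,\tau$ be as in the statement, and put

$$t_*=\tfrac12\min\{\tau,(p/(2L))^\lambda\}.$$

For small $\delta$ we have $t_*\ge c_\Lambda\sigma\tau\ge t_0$.

At time $t_*$ the stray mass is at most $1/4$. So at least a quarter of the mass lies in cores with centres in $[s(t_*)/(2L),2Ls(t_*)]$. There are boundedly many such cores, and hence one centre $p_0$ has $n_{p_0}(t_*)\ge c$. By the choice of $t_*$, we have $p=2^kp_0$ with $0\le k\le C_\Lambda$.

On $[t_*,2t_*]$, all $p'\ge p_0$ satisfy $q_{p'}\le C\sigma$. So (19) gives

$$\partial n_{p'}\ge-Cn_{p'}+cn_{p'/2}^2-C\sigma .$$

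Integrate this successively for $p'=2^jp_0$, $j=0,\dots,k$. For small $\delta$ we obtain $n_{2^jp_0}\ge c_\Lambda$ on $[2^{j/(k+1)}t_*,2t_*]$. In particular, $n_p(2t_*)\ge c_\Lambda$.

**Step 3: persistence.** On $[2t_*,\tau]$ we have $q_p\le\Lambda^\lambda$. By (19), $N=n_pe^{C_2q_p}$ satisfies

$$\partial N\ge N(1-C_2N)-C_\Lambda\omega .$$

For small $\delta$, the right side is positive near $N_0=\min\{c_\Lambda,1/(2C_2)\}$. So $N$ cannot fall below $N_0$. It follows that

$$\rho_p(\tau)\ge N_0e^{-C_2\Lambda^\lambda}-C_\Lambda\omega ,$$

which proves the lemma. ∎

## 5. Contraction after re-centring

**Proposition 5.** *For sufficiently small $\delta$, (16) implies that there are $\tau\in[e^\ell t_0,e^{2\ell}t_0]$ and a lattice $\Gamma'$ with $V_{\Gamma'}(\tau)\le\eta/100$.*

*Proof.* Let $\Lambda\ge L$, to be chosen at the end. The notation $o(\eta)$ refers to $\delta\to0$ with $\Lambda$ fixed, uniformly in $K,f,\Gamma,t_0$.

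By (17), there is $\tau\in[e^\ell t_0,e^{2\ell}t_0]$ with

$$D(\tau)\le2\eta/\ell=o(\eta).$$

In this proof $s$ means $s(\tau)$. Let $\mathcal P$ be the finite set of $p\in\Gamma$ whose cell meets $[\delta s/L,\Lambda s]$. Lemma 4, applied with a larger parameter, gives

$$\rho_p(t)\ge c_\Lambda\qquad(p\in\mathcal P,\ \tau/2\le t\le\tau). \tag{20}$$

**Step 1: each peak is narrow.** Let $pa_p$ be the mean of the normalised restriction of $f_\tau$ to $I_p$. Then $a_p\in[0.99,1.01]$. In $D_1(\tau)$, restrict $y$ to $I_p$ and use (11), (20) and Jensen's inequality. This gives

$$U:=\sum_{p\in\mathcal P}\int_{J_p}\frac{(x-pa_p)^2}p\,f_\tau(dx)\le C_\Lambda D(\tau)=o(\eta). \tag{21}$$

**Step 2: neighbouring peaks are aligned.** We claim that

$$G:=\sum_{p:\ p,2p\in\mathcal P}(p/s)^\lambda(a_{2p}-a_p)^2=o(\eta). \tag{22}$$

This is a discrete analogue of the entropy dissipation in [9]. To prove the claim, define time-independent functions

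$$v_p(x)=\min\{|x-pa_p|,\operatorname{dist}(x,J_p^c)\},\qquad w=\sum_{p\in\mathcal P}\frac{v_p^2}p,$$

and put $W(t)=\langle f_t,w\rangle$. Each $v_p$ is $1$-Lipschitz, vanishes outside $J_p$, and equals $|x-pa_p|$ on $I_p$. Also $W(\tau)\le U$.

Let $t\in[\tau/2,\tau]$. If $p,2p\in\mathcal P$ and $x,y\in I_p$, then $x+y\in I_{2p}$ and

$$2p(a_{2p}-a_p)=(x-pa_p)+(y-pa_p)-(x+y-2pa_{2p}).$$

Squaring and applying Cauchy–Schwarz gives

$$w(x+y)\ge\tfrac23p\,(a_{2p}-a_p)^2-\tfrac12\big(w(x)+w(y)\big).$$

For all other pairs use $w(x+y)\ge0$. By (20),

$$tp^{1+\gamma}f_t(I_p)^2=\rho_p(t)^2p^\lambda/t\ge c_\Lambda(p/s)^\lambda .$$

Together with (4) and (11), this yields $Q_1[w]\ge c_\Lambda G-CW$.

For the other kernels, the Lipschitz property gives $v_p(x+y)^2\ge v_p(y)^2-2xv_p(y)$. Hence

$$\Delta w\ge-w(x)-Cx\sqrt{w(y)/y}\qquad(x\le y).$$

On the support of $w$ we have $x\ge\delta s/(2L)$, so the rate in (6) is bounded by $C$. Using also (5),

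$$Q_2[w]+Q_3[w]\ge-CW-C\sigma\sqrt W\ge-CW-C\sigma^2 .$$

Thus $\partial W\ge c_\Lambda G-CW-C\sigma^2$ on $[\tau/2,\tau]$. Since $G$ does not depend on $t$ and $W(\tau/2)\ge0$, integration gives

$$G\le C_\Lambda\big(W(\tau)+\sigma^2\big)=o(\eta).$$

**Step 3: a common lattice.** Let $a=a_{\max\mathcal P}$. Write $a-a_p$ as the telescoping sum of the differences $a_{2^{j+1}p}-a_{2^jp}$. Minkowski's inequality gives

$$\Big(\sum_{p\in\mathcal P}(p/s)^\lambda(a-a_p)^2\Big)^{1/2}\le\sum_{j\ge0}2^{-j\lambda/2}\sqrt G=C\sqrt G .$$

Set $\Gamma'=a\Gamma$. For $p\in\mathcal P$ and $x\in J_p$,

$$\varphi_{\Gamma'}(x)\le\frac{(x-ap)^2}{ap}\le C\frac{(x-pa_p)^2}p+Cp\,(a-a_p)^2 .$$

Since $pf_\tau(J_p)\le C(p/s)^\lambda$ by (3), we conclude that

$$\int_{[\delta s/L,\Lambda s]}\varphi_{\Gamma'}\,df_\tau\le C(U+G)=o(\eta). \tag{23}$$

**Step 4: the tails.** Let $d_0=\operatorname{dist}(\log\Gamma,\log\Gamma')$. The triangle inequality on $\mathbb R/(\log2)\mathbb Z$ gives

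$$d_0\le d_\Gamma+d_{\Gamma'},\qquad d_{\Gamma'}\le d_\Gamma+d_0 .$$

Square the first inequality and integrate it against $xf_\tau$ over $[s/L,Ls]$. By (12), (17) and (23), $d_0^2/2\le4\eta+o(\eta)$. So $d_0^2\le9\eta$ for small $\delta$. The second inequality and (12) now give

$$\varphi_{\Gamma'}(x)\le4\varphi_\Gamma(x)+36\eta x .$$

By (3) and (18),

$$\int_{x<\delta s/L}\varphi_{\Gamma'}\,df_\tau\le4D_2(\tau)+C\eta\sigma=o(\eta),$$

$$\int_{x>\Lambda s}\varphi_{\Gamma'}\,df_\tau\le\frac{4T(\tau)+36B_2\eta}\Lambda\le\frac{C\eta}\Lambda .$$

The last constant does not depend on $\Lambda$. Fix $\Lambda$ with $C/\Lambda\le1/200$, and then take $\delta$ small. Adding (23) proves the proposition. ∎

Let $E(t)=\min_\Gamma V_\Gamma(t)$. The minimum exists by continuity in $\theta\in[1,2]$. Iterate Proposition 5, using (17) between consecutive re-centring times. These times tend to infinity, so for small $\delta$ every tame solution satisfies

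$$E(1)\le\eta\quad\Longrightarrow\quad E(t)\le2\eta\ \ (t\ge1),\qquad E(t)\le\eta/50\ \ (t\ge e^{2\ell}). \tag{24}$$

## 6. Failure of scaling

Let $\psi(x)=x^{1+i\nu}$ and $z(t)=\langle f_t,\psi\rangle$. Then $Z(\mu_t)=t^{-i\nu/\lambda}z(t)$.

**Lemma 6.** *Every tame solution satisfies*

$$8E\le1-|z|\le42E,\qquad |\partial z|\le C(\sqrt E+\sigma). \tag{25}$$

*Proof.* For $\Gamma=\theta2^{\mathbb Z}$,

$$1-\operatorname{Re}(\theta^{-i\nu}z)=\int\big(1-\cos(\nu d_\Gamma(x))\big)\,xf_t(dx).$$

We have $\nu d_\Gamma\in[0,\pi]$, and $2u^2/\pi^2\le1-\cos u\le u^2/2$ on that interval. By (12), the integral lies between $8V_\Gamma$ and $42V_\Gamma$. Minimising over $\theta$ proves the first claim.

The function $\psi$ is Lipschitz, with $|\psi(x)|=x$ and $\psi(2x)=2\psi(x)$. Therefore

$$|\Delta\psi|\le C\min\{x,y,|x-y|\}.$$

By (5), $|Q_2[\psi]|+|Q_3[\psi]|\le C\sigma$. If $K_1(x,y)>0$, then either $x,y$ lie in the same core or one of them is stray. In both cases

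$$|\Delta\psi|\le C\big(\sqrt{x\varphi(x)}+\sqrt{y\varphi(y)}\big).$$

By (4) and Cauchy–Schwarz, $|Q_1[\psi]|\le C\sqrt{V_\Gamma}$ for every $\Gamma$. ∎

**Proof of Theorem A.** The assumptions give $m_1(R)\le3R^\lambda$. They also give $M_2(1)\le2+\eta$, since $x^2\le(x-1)^2+2x$. By Lemma 1 the solution is tame, and (3) gives tightness. Since $\varphi_{2^{\mathbb Z}}(x)\le(x-1)^2$, we have $E(1)\le\eta$.

We prove (a)–(c) for *every* tame solution with $E(1)\le\eta$. By (24) and (25),

$$|Z(\mu_t)|\ge1-84\eta,\qquad |\partial\vartheta+\nu/\lambda|\le C(\sqrt\eta+\sigma).$$

For small $\delta$ this proves (a) and (b). It also gives $|Z(\mu_t)|\ge\frac12$ and $\vartheta(t)\to-\infty$.

Suppose that (SH) holds. Let $Y_t$ be the logarithm of a random variable with law $\mu_t$. By (3), both tails of $Y_t$ are exponentially small, uniformly in $t$. In particular, $h(t)=\mathbb EY_t$ is bounded and continuous.

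Since the limit in (SH) is nonzero, tightness forces $\log(S(t)/s(t))$ to be bounded for large $t$. Thus $Y_t-\log(S(t)/s(t))$ converges in law, and its mean converges too. Subtracting the mean, we find that $Y_t-h(t)$ converges in law. Hence

$$\mathbb E\,e^{i\nu(Y_t-h(t))}=|Z(\mu_t)|\,e^{i(\vartheta(t)-\nu h(t))}$$

has a limit, which is nonzero. Its continuous argument $\vartheta-\nu h$ must then converge. This contradicts $\vartheta\to-\infty$ and proves (c). ∎

**Proof of Corollary B.** Choose smooth homogeneous $K_1,K_2$ satisfying (2), and set $K_*=K_1+K_2$. For large $M$, the kernel $K_*+H_0/M$ is an $(A,\delta)$-kernel. Multiplying a kernel by $M$ only changes the time scale. This proves (i).

The ratio $K_*/H_0$ is a continuous function of $xy/(x+y)^2\in(0,1/4]$ and vanishes near $0$. By the Weierstrass theorem, for each $\varepsilon>0$ there is a polynomial $P$ with

$$\varepsilon\le P-K_*/H_0\le2\varepsilon .$$

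For small $\varepsilon$, the function $K_3=H_0P-K_*$ satisfies (2). This proves (ii).

In both cases $K_3/H$ takes values in a compact subset of $(0,\sigma^2)$, so (2) survives small perturbations. ∎

## 7. A periodic solution

We now prove Theorem C, so $K$ is continuous and homogeneous of degree $\gamma$. By homogeneity, if $(\mu_t)$ comes from a solution, then so does $(\mu_{at})$ for any $a>0$, on the corresponding time interval. Pieces of tame solutions with matching rescaled endpoints can therefore be concatenated.

We use the following theorem of Horn [11].

> Let $\mathcal S_0\subset\mathcal S_1\subset\mathcal S_2$ be nonempty convex subsets of a Banach space $X$, with $\mathcal S_0,\mathcal S_2$ compact and $\mathcal S_1$ open in $\mathcal S_2$. Let $F:\mathcal S_2\to X$ be continuous. Suppose that, for some $m\ge1$, $F^j(\mathcal S_1)\subset\mathcal S_2$ for $j\le m$, and $F^j(\mathcal S_1)\subset\mathcal S_0$ for $j=m,m+1$. Then $F$ has a fixed point in $\mathcal S_0$.

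**Step 1: compactness.** Every sequence of tame solutions has a subsequence along which $\mu_t$ converges weakly, locally uniformly in $t$, and the limit is tame.

Indeed, (3) gives tightness and passes to the limit. For $g\in C_c^1(0,\infty)$, the functions $\langle f_t,g\rangle$ are uniformly Lipschitz by (4) and (5), so Arzelà–Ascoli applies. The kernel $K$ is bounded by a multiple of $H$. By (7) and the unit mass, pairs outside $[\varepsilon,1/\varepsilon]^2$ therefore contribute $O(\varepsilon^{1-\beta})$ to (1), uniformly along the sequence. Continuity of $K$ now lets us pass to the limit in (1).

For $0<\xi<1$, let $\mathcal K_\xi$ be the set of probability measures $\mu$ supported in $[\xi,\infty)$ with

$$\mu((0,R])\le B_1R^\lambda\quad(R>0),\qquad \int x\,d\mu\le B_2 .$$

This set is convex and compact in the dual of the space of bounded Lipschitz functions, whose norm induces weak convergence on it.

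Each $\mu\in\mathcal K_\xi$ determines a tame solution with $f_1(dx)=x^{-1}\mu(dx)$. The map $(\mu,t)\mapsto\mu_t$ is continuous, by the compactness just proved and uniqueness for regular data.

**Step 2: the return map.** Let $\mathcal S_0,\mathcal S_1,\mathcal S_2$ consist of the $\mu\in\mathcal K_\xi$ for which $Z(\mu)$ is real and lies in

$$[1-\eta,1],\qquad(1-8\eta,1],\qquad[1-85\eta,1],$$

respectively. These sets contain the point mass at $1$. They have the convexity and topological properties required in Horn's theorem.

For $\mu\in\mathcal S_2$, (25) gives $E(1)\le11\eta$. For small $\delta$, (13) then gives $E(t)\le12\eta$ on $[1,e^\lambda]$. By (25), the argument of $Z(\mu_t)$, started at $0$, decreases strictly on this interval at speed $\nu/\lambda+o(1)$ in $\log t$. It therefore reaches $-2\pi$ at a unique time

$$b(\mu)=2^\lambda+o(1)\in(e^{\lambda/2},e^\lambda),$$

which depends continuously on $\mu$. Here $o(1)$ refers to $\delta\to0$, uniformly in $\mu$ and $\xi$. From now on $\delta$ is fixed.

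Rescaling moves some mass below $\xi$. We return it along its own dyadic lattice. Choose a continuous $\zeta\ge0$, supported in $[1,4]$, with $\sum_{k\in\mathbb Z}\zeta(2^kx)=1$ for all $x>0$. Let $\Pi_\xi$ move a fraction $\zeta(2^kx/\xi)$ of the mass at $x$ to $2^kx$, for each $k\ge1$, and leave the rest in place.

The map $\Pi_\xi$ is weakly continuous, preserves $Z$, and produces measures supported in $[\xi,\infty)$. It moves only mass lying below $2\xi$, and moves it upward to sizes at most $4\xi$. Also, (9) gives $\int x\,d\mu_{b(\mu)}\le0.9B_2$. Hence, for small $\xi$,

$$F_\xi(\mu)=\Pi_\xi\,\mu_{b(\mu)}$$

is a continuous map from $\mathcal S_2$ to $\mathcal K_\xi$, and $Z(F_\xi(\mu))=|Z(\mu_{b(\mu)})|$.

**Step 3: a fixed point.** Let $m=\lceil4\ell/\lambda\rceil$. We claim that $F_\xi$ satisfies Horn's conditions for all small $\xi$.

Otherwise there are $\xi_n\to0$, points of the corresponding sets $\mathcal S_1$, and a fixed $j\le m+1$, such that the $j$-th iterate of each point is the first to violate the conditions. Apply Step 1 to the solutions starting from the iterates of orders $0,\dots,j$, and extract so that the return times converge.

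The mass moved by $\Pi_{\xi_n}$ is $O(\xi_n^\lambda)$. So the limiting pieces have matching endpoints and concatenate to a tame solution. By (25), this solution has $E(1)\le\eta$. At its $j$-th junction, which occurs at a time at least $e^{j\lambda/2}$, one of the following holds:

- $1-|z|\ge85\eta$;
- $j\ge m$ and $1-|z|\ge\eta$.

Both contradict (24) and (25). This proves the claim.

Thus $F_\xi$ has a fixed point in $\mathcal S_0$. Let $\xi\to0$ and apply Step 1 once more. We obtain a tame solution with $E(1)\le\eta$ and $\mu_b=\mu_1$, where $b>1$ and $|b-2^\lambda|\le\kappa$.

Restrict this solution to $[1,b]$ and extend it by scaling to all $t>0$. The extension satisfies $\mu_{bt}=\mu_t$ and is tame on $[1,\infty)$. By Section 6 it satisfies (a)–(c). This proves Theorem C. ∎

## References

1. D. Bakry, P. Cattiaux, A. Guillin, *Rate of convergence for ergodic continuous Markov processes: Lyapunov versus Poincaré*, J. Funct. Anal. 254 (2008).
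2. M. Bonacini, B. Niethammer, J. J. L. Velázquez, *Solutions with peaks for a coagulation-fragmentation equation. Part I: stability of the tails*, arXiv:1906.08965.
3. M. Bonacini, B. Niethammer, J. J. L. Velázquez, *Solutions with peaks for a coagulation-fragmentation equation. Part II: aggregation in peaks*, arXiv:1906.08966.
4. J. A. Cañizo, S. Throm, *The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel*, arXiv:1910.08015.
5. P. G. J. van Dongen, M. H. Ernst, *Scaling solutions of Smoluchowski's coagulation equation*, J. Stat. Phys. 50 (1988).
6. M. Escobedo, S. Mischler, M. Rodriguez Ricard, *On self-similarity and stationary problem for fragmentation and coagulation models*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).
7. M. A. Ferreira, J. Lukkarinen, A. Nota, J. J. L. Velázquez, *Non-power law constant flux solutions for the Smoluchowski coagulation equation*, arXiv:2207.09518.
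8. N. Fournier, Ph. Laurençot, *Existence of self-similar solutions to Smoluchowski's coagulation equation*, Comm. Math. Phys. 256 (2005).
9. P. Gabriel, H. Martin, *Periodic asymptotic dynamics of the measure solutions to an equal mitosis equation*, arXiv preprint (2019).
10. M. Herrmann, B. Niethammer, J. J. L. Velázquez, *Instabilities and oscillations in coagulation equations with kernels of homogeneity one*, arXiv:1606.09405.
11. W. A. Horn, *Some fixed point theorems for compact maps and flows in Banach spaces*, Trans. Amer. Math. Soc. 149 (1970), 391–404.
12. Ph. Laurençot, B. Niethammer, J. J. L. Velázquez, *Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel*, arXiv:1603.02929.
13. F. Leyvraz, *Scaling theory and exactly solved models in the kinetics of irreversible aggregation*, Phys. Rep. 383 (2003); arXiv:cond-mat/0305670.
14. G. Menon, R. L. Pego, *Approach to self-similarity in Smoluchowski's coagulation equations*, Comm. Pure Appl. Math. 57 (2004), 1197–1232.
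15. J. R. Norris, *Smoluchowski's coagulation equation: uniqueness, non-uniqueness and a hydrodynamic limit for the stochastic coalescent*, Ann. Appl. Probab. 9 (1999); arXiv:math/9801145.
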